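\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{mdef}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\title[Manifolds as leaves]{Transverse blow-ups and their application to the realization of manifolds as leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer Sondow's realization question in high codimension: every connected smooth manifold is diffeomorphic to a leaf of a smooth foliation of a closed manifold. In fact, a single foliation of a closed manifold of dimension $11p+10$ has all connected $p$-manifolds among its leaves. The proof stretches a manifold, in the manner of a foliated cone, until its topology can be stored in the transverse coordinates.
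\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a connected smooth manifold of dimension $p$. Sondow asked in \cite{Sondow} when $W$ is diffeomorphic to a leaf of a foliation of a compact manifold. Only non-compact $W$ are of interest. Their ends have to accumulate somewhere, and one might expect this recurrence to restrict their topology.

In codimension one it does. Every surface is a leaf \cite{CC}, but Ghys \cite{Ghys} and Inaba, Nishimori, Takamura and Tsuchiya \cite{INTT} found manifolds of higher dimension which are not leaves of any codimension one foliation of a compact manifold. Meni\~no Cot\'on and Schweitzer \cite{MS} proved the same for certain exotic $\R^4$'s and transversely $C^2$ foliations.

These arguments, however, rely on the ordering of a one dimensional transversal. In arbitrary codimension, Attie and Hurder \cite{AH} obtained obstructions to realizing a given \emph{metric}, which leave the underlying manifold free to occur with another one. The closest positive result known to us is due to \'Alvarez L\'opez and Barral Lij\'o \cite{AB}. Combined with Greene's theorem \cite{Greene}, it shows that every connected manifold is a leaf of a compact foliated \emph{space}, whose transversals need not be manifolds. To our knowledge it has remained open whether every manifold is a leaf of a foliation of a closed manifold when the codimension is unrestricted.

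We show that this is so, and that the foliation can be chosen once and for all.

\begin{thm*}[\ref{thm:main}]
For every $p\geq1$ there is a closed connected manifold $M$ of dimension $11p+10$ with a $p$-dimensional $C^\infty$ foliation $\cF$ such that every connected $p$-manifold is diffeomorphic to a leaf of $\cF$. This leaf can be chosen proper, without holonomy and of polynomial growth.
\end{thm*}

An illustrative case is $p=4$. One foliation of a closed $54$-manifold contains every exotic $\R^4$ as a leaf, and every countable group is the fundamental group of one of its leaves.

The method borrows the theme of slow variation from Wulff's work \cite{Wulff} on the foliated cones of Roe \cite{Roe}. There, the metric is blown up transversely to a foliation and the cone parameter is slowed down. Data which live on the leaf space then vary slowly, whatever their transverse derivatives were before. For this reason they commute asymptotically with leafwise operators and can be used to twist them \cite[Sections 5, 9]{Wulff}. Two steps of our construction resemble this mechanism, though we do not need the $K$-theory built on it.

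First, we stretch $W\subset\R^m$ along cones until the projection onto its normal bundle varies slowly (Section \ref{sec:cones}). Such a projection can be rounded, so that $W$ is described by an array of tiles from a fixed finite set (Section \ref{sec:tiles}). Second, we blow up $\R^m$ transversely to its $m$ foliations by coordinate hyperplanes. The position of a tile in a list of all tiles is a sum of wildly growing functions on the $m$ leaf spaces, and the blow-up gives these functions bounded derivatives. We use them to twist a product of flows. The twisted flows still commute, and their orbits read off the array (Section \ref{sec:action}). The leaves are cut out of these orbits in Section \ref{sec:foliation}.

Several other ideas are borrowed as well. Submanifolds are described by the Pontryagin--Thom construction. Sequences are stored in Smale's horseshoe \cite{Smale}, as in Moore's simulation of Turing machines \cite{Moore}. An $m$-dimensional array is read from $m+1$ one dimensional lists by the covering trick from the superposition theorems of Kolmogorov \cite{Kolmogorov} and Ostrand \cite{Ostrand}. The foliation is closed up by Thurston's existence theorem \cite{Thurston}, which is the deepest result we quote.

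We do not determine the least possible codimension. In particular, the question remains open in codimension two.

Throughout, manifolds are Hausdorff and second countable, and have no boundary unless this is stated. Manifolds, foliations and maps between manifolds are of class $C^\infty$. We fix $p\geq1$ and put
\[m=2p+1,\qquad k=m-p.\]

\section{Basic definitions}\label{sec:basic}

We first state Thurston's theorem. Then we introduce the maps by which submanifolds of $\R^m$ will be described.

\subsection{Leaves and Thurston's theorem}
A leaf is \emph{proper} if its manifold topology agrees with its subspace topology. A leaf in a closed manifold has \emph{polynomial growth} if the volumes of its intrinsic balls about some point are bounded by a polynomial in the radius. This does not depend on the ambient Riemannian metric.

\begin{thm}[\cite{Thurston}]\label{thm:thurston}
Let $M$ be a closed manifold, $K\subset M$ compact, and $f:M\to N$ a map into a manifold with a foliation $\cG$ of codimension $q\geq2$ and normal bundle $\nu=TN/T\cG$. Suppose that there is a fibrewise surjective bundle map $TM\to f^*\nu$ which near $K$ equals $df$ followed by the projection to $\nu$. Then $M$ carries a foliation of codimension $q$ which coincides with $f^*\cG$ near $K$.
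\end{thm}

This is the relative form of the existence theorem, applied to the Haefliger structure $f^*\cG$. Other proofs are given in \cite{EM,Meigniez}.

\subsection{Uniformly transverse maps}
Let $\mathrm{Sym}$ be the space of real symmetric $m\times m$ matrices with the operator norm, and $\Gr\subset\mathrm{Sym}$ the set of projections of rank $k$. If $\dist(Q,\Gr)<1/2$, the spectral projection $\Pi(Q)$ of $Q$ for the interval $(1/2,\infty)$ lies in $\Gr$ and depends smoothly on $Q$. Put
\[E=\R^m\oplus\mathrm{Sym},\qquad G=\{(v,Q)\in E:\ \dist(Q,\Gr)<1/4,\ \Pi(Q)v=0\}.\]
Then $G$ is a submanifold of codimension $k$. It is closed in the open set $E_0=E\setminus(\overline G\setminus G)$. Hence the set of transverse jets
\[\cT=\{(e,L)\in E_0\times\Hom(\R^m,E):\ e\notin G\ \text{ or }\ L(\R^m)+T_eG=E\}\]
is open.

\begin{mdef}
For $\varphi:\R^m\to E$ we write $j\varphi=(\varphi,d\varphi)$ and $Z(\varphi)=\varphi^{-1}(G)$. We call $\varphi$ \emph{uniformly transverse} if $j\varphi$ takes values in a compact subset of $\cT$.
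\end{mdef}

In this case $Z(\varphi)$ is a $p$-dimensional submanifold which is closed as a subset of $\R^m$. Its diffeomorphism type is stable, even if it is not compact:

\begin{lem}\label{lem:stable}
For every compact $\cK\subset\cT$ there is $\varepsilon>0$ with the following property. If $j\varphi$ takes values in $\cK$ and $\sup|j\varphi'-j\varphi|\leq\varepsilon$, then $\varphi'$ is uniformly transverse and $Z(\varphi')$ is diffeomorphic to $Z(\varphi)$.
\end{lem}

\begin{proof}
Choose $\varepsilon$ such that the closed $\varepsilon$-neighbourhood $\cK'$ of $\cK$ lies in $\cT$. The jets of $\varphi_t=(1-t)\varphi+t\varphi'$ lie in $\cK'$. Thus
\[\mathcal Z=\{(x,t)\in\R^m\times[0,1]:\ \varphi_t(x)\in G\}\]
is a closed subset and a submanifold with boundary, and $t$ is a submersion on it.

By compactness, the surjections $\R^m\to E/T_eG$ given by the pairs $(e,L)\in\cK'$ with $e\in G$ have right inverses of uniformly bounded norm. Moreover, $\partial_t\varphi_t$ is bounded. So if we take at each point of $\mathcal Z$ the shortest tangent vector of the form $(\xi,1)$, we get a smooth bounded vector field. As $\mathcal Z$ is closed, its flow lines exist for all $t\in[0,1]$. The flow is the desired diffeomorphism.
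\end{proof}

\section{Cones and slowly varying projections}\label{sec:cones}

In this section we describe all $p$-manifolds by maps which obey one and the same set of bounds.

\begin{mdef}
A $p$-dimensional submanifold $W\subset\R^m$, closed as a subset, is \emph{$\delta$-flat} if the following holds for each $w\in W$. There are an affine $p$-plane $A$ and a map $g$ from $A$ to its normal space, with derivatives of order $0,\dots,3$ bounded by $\delta$, such that $W$ agrees with the graph of $g$ in the ball $B(w,10)$.
\end{mdef}

One rescaling makes a compact submanifold $\delta$-flat. In general the scale has to grow without bound, and we let it do so along cones.

\begin{prop}\label{prop:flat}
For each $\delta>0$, every $p$-manifold is diffeomorphic to a $\delta$-flat submanifold of $\R^m$.
\end{prop}

\begin{proof}
Choose an embedding $\iota:W\to\R^{2p}$ \cite{Whitney} and a proper function $f:W\to(0,\infty)$ with $f\geq1/2$ for which all integers are regular values. Each $\Sigma_j=f^{-1}(j)$ is compact and has a collar $\Sigma_j\times(-3\varepsilon_j,3\varepsilon_j)$ on which $f(x,t)=j+t$. We take these collars disjoint. On the collar, replace $\iota(x,t)$ by $\iota(x,\vartheta(t))$, where $\vartheta$ is a self-map of the interval which vanishes on $[-\varepsilon_j,\varepsilon_j]$ and is the identity near the ends. The new $\iota$ still embeds each level set in the collar. Hence $(f,\iota)$ is a proper embedding, and we may assume that
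\[W\subset\R\times\R^{2p},\qquad W\cap\{|t-j|\leq\varepsilon_j\}=[j-\varepsilon_j,j+\varepsilon_j]\times\Sigma_j.\]

Let $W_j=W\cap\{j\leq t\leq j+1\}$, and extend it to $\widehat W_j$ by attaching the cylinders $(-\infty,j]\times\Sigma_j$ and $[j+1,\infty)\times\Sigma_{j+1}$. Up to translations, $\widehat W_j$ has a compact family of local pieces. So for large $r$, in every ball of radius $30$ centred on it, the dilate $r\widehat W_j$ is the graph of a map of $C^3$-norm $O(1/r)$. Choose $R_0<R_1<\dots$ such that this norm is much smaller than $\delta$ for all $r\geq R_j$.

Now place translates of the $R_jW_j$ one after the other along the $t$-axis, with a gap of length $\ell_j$ between $R_{j-1}W_{j-1}$ and $R_jW_j$. Fill the gap with the neck
\[\{(t,\rho(t)x):\ x\in\Sigma_j\},\]
where $\rho$ increases from $R_{j-1}$ to $R_j$ and is constant within distance $60$ of both ends. The result is a closed subset and a submanifold. It is diffeomorphic to $W$, because we have only lengthened collars.

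Within distance $60$ of the piece $R_jW_j$, in the $t$-direction, it agrees with a translate of $R_j\widehat W_j$. Near a point of the neck with first coordinate $t_0$, it is the image of the cylinder $\R\times\rho(t_0)\Sigma_j$ under
\[(t,u)\mapsto(t,\rho(t)u/\rho(t_0)).\]
This cylinder is modelled on an end of $\rho(t_0)\widehat W_{j-1}$, and $\rho(t_0)\geq R_{j-1}$. By taking $\ell_j$ large we can make the first three derivatives of $\rho$ as small as we like. Since $u$ stays in a bounded set independent of $\ell_j$, the displayed map is then as $C^3$-close to the identity as we like on the relevant balls. Thus the result is $\delta$-flat for suitable $\ell_j$.
\end{proof}

Fix a non-increasing function $\beta:[0,\infty)\to[0,1]$ which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Suppose that the nearest point projection $\pi$ onto $W$ is defined and smooth near $\{x:\dist(x,W)\leq2\}$. Let $v(x)=x-\pi(x)$, and let $P(x)\in\Gr$ be the projection onto the normal space of $W$ at $\pi(x)$. Define
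\[\varphi_W(x)=\beta(|v(x)|)\,(v(x),P(x)),\]
extended by zero to $\R^m$.

\begin{lem}\label{lem:thom}
There are $\delta>0$, $C_0>0$ and a compact set $\cK_0\subset\cT$, depending only on $p$, such that for every $\delta$-flat $W$ the map $\varphi_W$ is defined and satisfies
\[Z(\varphi_W)=W,\qquad j\varphi_W(\R^m)\subset\cK_0,\qquad |d^2\varphi_W|\leq C_0.\]
\end{lem}

\begin{proof}
Assume first that $\varphi_W$ is defined. We have $\dist(\beta P,\Gr)=1-\beta$ and $Pv=v$. So $\varphi_W(x)\in\overline G$ forces $\beta\geq3/4$, then $\Pi(\beta P)=P$, and then $v=0$. Hence $\varphi_W^{-1}(\overline G)=\varphi_W^{-1}(G)=W$.

If $W=A$ is an affine plane and $x\in A$, then $d\varphi_A(x)\xi=(P\xi,0)$, whereas $T_{(0,P)}G=\{(\dot v,\dot Q):P\dot v=0\}$. Therefore the jets of all the maps $\varphi_A$ lie in $\cT$. They form a compact set, being parametrized by the pairs $(v,P)$ with $Pv=v$ and $|v|\leq2$. Let $\cK_0\subset\cT$ be a compact neighbourhood of this set.

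Now let $W$ be $\delta$-flat. If $\dist(x,W)>2$, then $\varphi_W$ vanishes near $x$. Otherwise choose $w\in W$ with $|x-w|\leq2$, and $A,g$ as in the definition. For $x'$ close to $x$, the nearest points of $W$ and of the graph of $g$ lie in $B(w,5)$, so they coincide. For small $\delta$, the squared distance from $x'$ to a point of the graph is a strictly convex function on $A$. Its unique critical point solves an equation involving only $g$ and $dg$. By the implicit function theorem, $\pi$ and $P$ are smooth near $x$, and their derivatives of order at most two converge to those for $A$ as $\delta\to0$, uniformly in $W$ and $x$. The claims follow.
\end{proof}

\section{Finitely many tiles}\label{sec:tiles}

The uniform bounds allow us to round $\varphi_W$ to finitely many values.

\begin{mdef}
A \emph{tile} is a map $\tau:[0,1]^m\to E_0$ whose restriction to each open face of the cube, including the interior and the vertices, is transverse to $G$. Let $\cA$ be a set of tiles. A smooth map $\varphi:\R^m\to E$ is \emph{tiled by $\cA$} if
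\[\tau_n:=\varphi(n+\cdot)|_{[0,1]^m}\in\cA\qquad\text{for all }n\in\Z^m.\]
\end{mdef}

\begin{prop}\label{prop:tiles}
There is a finite set $\cA$ of tiles such that every $p$-manifold is diffeomorphic to $Z(\varphi)$ for some $\varphi$ tiled by $\cA$.
\end{prop}

\begin{proof}
Choose $B\in C_c^\infty(\R^m)$ with
\[\sum_{n\in\Z^m}B(x-n)=1,\qquad\sum_{n\in\Z^m}B(x-n)\,n=x.\]
For instance, convolve $\prod_i\max(0,1-|x_i|)$ with an even mollifier. Fix a lattice $\Gamma\subset E$.

By Proposition \ref{prop:flat} we may assume that $W$ is as in Lemma \ref{lem:thom}. For $0<\eta<1$, let $e_n$ be a point of $\eta^2\Gamma$ nearest to $\varphi_W(\eta n)$, and put
\[\varphi'(x)=\sum_nB(x/\eta-n)\,e_n.\]
Let $T$ be the affine Taylor polynomial of $\varphi_W$ at a point $x_0$. For the boundedly many $n$ which contribute near $x_0$ we have $e_n=T(\eta n)+O(\eta^2)$, and $\sum_nB(x/\eta-n)T(\eta n)=T(x)$. Hence
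\[|\varphi'-\varphi_W|=O(\eta^2),\qquad|d\varphi'-d\varphi_W|=O(\eta),\]
with constants independent of $W$. By Lemma \ref{lem:stable} applied to $\cK_0$, we can fix $\eta$, independently of $W$, such that $\varphi'$ is uniformly transverse and $Z(\varphi')\cong W$.

The $e_n$ belong to a finite set independent of $W$, because $\varphi_W$ is bounded in terms of $\cK_0$. So, as $W$ and $n$ vary, there are only finitely many maps
\[\psi:(0,2)^m\to E_0,\qquad\psi(x)=\varphi'(\eta(n+x)).\]
Each is transverse to $G$. By parametric transversality, for almost every $s\in(0,1)^m$ the restriction of $x\mapsto\psi(x+s)$ to each open face of $[0,1]^m$ is transverse to $G$. Fix one $s$ which works for all $\psi$, and let $\cA$ consist of the resulting tiles. Then $\varphi(x)=\varphi'(\eta(x+s))$ is tiled by $\cA$, and $Z(\varphi)\cong W$.
\end{proof}

From now on we fix such a set $\cA$, and we extend each of its tiles to a smooth map $\R^m\to E$.

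\section{The transverse blow-up and the twisted action}\label{sec:action}

We now construct an action of $\R^m$ on a closed manifold whose orbits display all maps tiled by $\cA$, after a suitable blow-up.

\subsection{Signals}
In one variable no blow-up is needed.

\begin{mdef}
Let $V$ be a finite dimensional vector space. A family of maps $u:\R\to V$ is \emph{of finite type} if there are only finitely many restrictions $u(n+\cdot)|_{[-1,1]}$ with $u$ in the family and $n\in\Z$.
\end{mdef}

\begin{lem}\label{lem:signals}
For every family of finite type there are a closed $3$-manifold $Y$, a nowhere vanishing vector field $X$ on $Y$ with flow $\Phi$, and a map $O:Y\to V$, such that each member of the family has the form $t\mapsto O(\Phi^tz)$ for some $z\in Y$.
\end{lem}

\begin{proof}
Let $u_1,\dots,u_N$ be the restrictions in question. A power of Smale's horseshoe \cite{Smale} is a diffeomorphism $g$ of $S^2$ with disjoint compact sets $R_1,\dots,R_N\subset S^2$ such that, for every sequence $(a_n)\in\{1,\dots,N\}^\Z$, some point $x$ satisfies $g^nx\in R_{a_n}$ for all $n$. Choose functions $\kappa_a$ on $S^2$ which are $1$ on $R_a$ and $0$ on the other sets. Choose also $b\in C_c^\infty((-1,1))$ with $\sum_nb(t-n)=1$.

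Let $Y$ be the quotient of $S^2\times\R$ by $(x,t+1)\sim(gx,t)$, and let $X=\partial_t$. The locally finite sum
\[O(x,t)=\sum_{n\in\Z}\sum_{a=1}^N\kappa_a(g^nx)\,(bu_a)(t-n)\]
descends to $Y$. Given $u$, choose $x$ for the sequence defined by $u(n+\cdot)|_{[-1,1]}=u_{a_n}$. Then $O(x,t)=\sum_nb(t-n)u(t)=u(t)$.
\end{proof}

\subsection{The blow-up}
Fix an injection $e:\Z\to\N$ and put
\[a_i(n)=2^{me(n)+i}\quad(n\in\Z,\ 1\leq i\leq m),\qquad\alpha(n_1,\dots,n_m)=\sum_{i=1}^ma_i(n_i).\]
By uniqueness of binary expansions, $\alpha:\Z^m\to\Z$ is injective. We call $\alpha(n)$ the \emph{address} of $n$. Each summand depends only on a leaf of one of the hyperplane foliations $\{x_i=\mathrm{const}\}$. We replace the hyperplanes $x_i=n$ by slabs which are so thick that $a_i$ can be interpolated with bounded derivative.

Fix $\sigma:\R\to[0,1]$ with $\sigma=0$ on $(-\infty,0]$, $\sigma=1$ on $[1,\infty)$ and $\sigma'>0$ on $(0,1)$. For given $i$ put $\Delta_n=a_i(n+1)-a_i(n)\neq0$. Divide $\R$ into consecutive closed intervals with integer endpoints,
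\[\dots,\ I_n,\ J_{n,0},\ J_{n,1},\ \dots,\ J_{n,m},\ I_{n+1},\ \dots,\]
where $I_n$ has length $1$ and $J_{n,h}$ has length $|\Delta_n|+2$. Define
\[\lambda_i(y)=\begin{cases}n+\sigma(y-c)&\text{on }I_n=[c,c+1],\\ n+1&\text{on each }J_{n,h}.\end{cases}\]
The \emph{blow-down map} is $\Lambda=\lambda_1\times\dots\times\lambda_m:\R^m\to\R^m$.

For each $h\in\{0,\dots,m\}$ we define three more functions $\chi_{i,h}$, $\mu_{i,h}$, $\psi_{i,h}$. Between $J_{n-1,h}$ and $J_{n,h}$ they are constant, with values $1$, $n$ and $a_i(n)$, respectively. On $J_{n,h}=[c,c+|\Delta_n|+2]$ they are
\begin{align*}
\chi_{i,h}(y)&=1-\sigma(y-c)+\sigma(y-c-|\Delta_n|-1),\\
\mu_{i,h}(y)&=n+\sigma(y-c-1),\\
\psi_{i,h}(y)&=a_i(n)+\sgn(\Delta_n)\sum_{l=1}^{|\Delta_n|}\sigma(y-c-l).
\end{align*}
Finally, let $\xi_{i,h}=\lambda_i-\mu_{i,h}$. One may picture $m+1$ reading heads which move to the next address one after the other. The function $\chi_{i,h}$ switches the $h$-th head off while it moves. All these functions are smooth, and the formulas give:

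\begin{enumerate}
\item[(B1)] On each interval $[l,l+1]$ with $l\in\Z$, each of $\chi_{i,h}$, $\xi_{i,h}$ and $\psi'_{i,h}$ is a translate of one of $0$, $1$, $\sigma$, $1-\sigma$, $\pm\sigma'$.
\item[(B2)] If $\chi_{i,h}(y)\neq0$, then $n=\mu_{i,h}(y)$ is an integer, $\psi_{i,h}(y)=a_i(n)$, and $\xi_{i,h}(y)=\lambda_i(y)-n\in[0,1]$.
\item[(B3)] We have $0\leq\chi_{i,h}\leq1$. For given $i$ and $y$, there is at most one $h$ with $\chi_{i,h}(y)\neq1$.
\end{enumerate}

Although the slabs have unbounded thickness, the blow-up costs no transversality:

\begin{lem}\label{lem:blowup}
There is a compact set $\cK_1\subset\cT$ such that for every $\varphi$ tiled by $\cA$ the jet $j(\varphi\circ\Lambda)$ takes values in $\cK_1$. Moreover, $Z(\varphi\circ\Lambda)$ is diffeomorphic to $Z(\varphi)$.
\end{lem}

\begin{proof}
For each $y\in\R^m$ there are $n\in\Z^m$ and $t\in[0,1]^m$ with $\lambda_i(y_i)=n_i+\sigma(t_i)$ and $\lambda_i'(y_i)=\sigma'(t_i)$. So the jet lies in the compact set $\cK_1$ of all pairs
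\[\bigl(\tau(x),\ d\tau(x)\circ\operatorname{diag}(\sigma'(t_1),\dots,\sigma'(t_m))\bigr),\]
where $\tau\in\cA$, $t\in[0,1]^m$ and $x_i=\sigma(t_i)$. Now $\sigma'(t_i)=0$ exactly if $x_i\in\{0,1\}$. The image of the diagonal matrix is therefore the tangent space of the open face containing $x$. By the definition of a tile, $\cK_1\subset\cT$.

For $\varepsilon>0$, the maps $\lambda_i+\varepsilon\arctan$ are diffeomorphisms of $\R$. Let $\Lambda_\varepsilon$ be their product. The derivatives $d\varphi$, $d^2\varphi$ and $d\Lambda$ are bounded, so $j(\varphi\circ\Lambda_\varepsilon)\to j(\varphi\circ\Lambda)$ uniformly as $\varepsilon\to0$. For small $\varepsilon$, Lemma \ref{lem:stable} gives
\[Z(\varphi\circ\Lambda)\cong Z(\varphi\circ\Lambda_\varepsilon)=\Lambda_\varepsilon^{-1}(Z(\varphi))\cong Z(\varphi).\qedhere\]
\end{proof}

\subsection{The twisted action}
Choose $\zeta\in C_c^\infty((-1/2,1/2))$ with $\zeta(0)=1$ and $\zeta<1$ elsewhere. Let $(\delta_\tau)_{\tau\in\cA}$ be the standard basis of $\R^\cA$. We consider two kinds of signals. The $m$ \emph{clocks} are
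\[\bigl(\zeta,\ (\chi_{i,h},\xi_{i,h},\psi'_{i,h})_{0\leq h\leq m}\bigr):\R\to\R^{3m+4},\qquad1\leq i\leq m.\]
The \emph{list} of a map $\varphi$ tiled by $\cA$ is
\[S_\varphi:\R\to\R^\cA,\qquad S_\varphi(t)=\sum_{n\in\Z^m}\zeta(t-\alpha(n))\,\delta_{\tau_n}.\]
Regard all of them as maps to $\R^{3m+4}\oplus\R^\cA$. By (B1) and the injectivity of $\alpha$, they form a family of finite type.

Let $Y,X,\Phi,O$ be given by Lemma \ref{lem:signals}. Denote the components of $O$ by $\tilde\zeta$, $\tilde\chi_h$, $\tilde\xi_h$, $\tilde\rho_h$ and $\tilde S_\tau$, where $\tilde\rho_h$ corresponds to $\psi'_{i,h}$. Choose points $o_i\in Y$ which produce the clocks and $o_\varphi\in Y$ which produce the lists.

On the closed manifold
\[\widehat Y=Y^m\times Y^{m+1}\ni z=(z_1,\dots,z_m;\,z'_0,\dots,z'_m)\]
let $X_i$ and $X'_h$ be the copies of $X$ on the factors. We twist the $X_i$ by putting
\[V_i=X_i+\sum_{h=0}^m\tilde\rho_h(z_i)\,X'_h,\qquad1\leq i\leq m.\]
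The twisting functions of $V_i$ are constant along $X_l$ for $l\neq i$ and along all $X'_h$. Hence $[V_i,V_l]=0$. The $V_i$ are pointwise linearly independent, so they generate a locally free action of $\R^m$. Let $\cG$ be its orbit foliation. Its codimension is $3(2m+1)-m=5m+3$.

Put $w_h(z)=\prod_i\tilde\chi_h(z_i)$ and $w=\sum_hw_h$. On the open set $\widehat Y_0=\{w>1/2\}$ define
\[F(z)=\frac1{w(z)}\sum_{h=0}^mw_h(z)\sum_{\tau\in\cA}\tilde S_\tau(z'_h)\ \tau\bigl(\tilde\xi_h(z_1),\dots,\tilde\xi_h(z_m)\bigr)\in E.\]
Neither the action nor $F$ depends on a particular $\varphi$.

\begin{prop}\label{prop:orbit}
For every $\varphi$ tiled by $\cA$ there is an embedding $\gamma_\varphi:\R^m\to\widehat Y$ onto an orbit such that
\[\partial_i\gamma_\varphi=V_i\circ\gamma_\varphi,\qquad w\circ\gamma_\varphi\geq1,\qquad F\circ\gamma_\varphi=\varphi\circ\Lambda.\]
\end{prop}

\begin{proof}
Let $t_h(y)=\sum_i\psi_{i,h}(y_i)$ and
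\[\gamma_\varphi(y)=\bigl(\Phi^{y_1}o_1,\dots,\Phi^{y_m}o_m;\ \Phi^{t_0(y)}o_\varphi,\dots,\Phi^{t_m(y)}o_\varphi\bigr).\]
Since $\tilde\rho_h(\Phi^{y_i}o_i)=\psi'_{i,h}(y_i)$, we have $\partial_i\gamma_\varphi=V_i\circ\gamma_\varphi$. Thus $\gamma_\varphi$ is an immersion onto an orbit.

Suppose that $\gamma_\varphi(y^{(l)})\to\gamma_\varphi(y)$. Applying $\tilde\zeta\circ\Phi^{-y_i}$ to the $i$-th component gives $\zeta(y_i^{(l)}-y_i)\to1$, and hence $y^{(l)}\to y$. So $\gamma_\varphi$ is injective and an embedding.

Fix $y$ and let $z=\gamma_\varphi(y)$. By (B3), each of the $m$ coordinates of $y$ spoils at most one of the $m+1$ indices $h$. Hence $w_h(z)=1$ for some $h$, and $w(z)\geq1$.

Now let $h$ be any index with $w_h(z)\neq0$. By (B2), the numbers $n_i=\mu_{i,h}(y_i)$ are integers, $t_h(y)=\alpha(n)$, and
\[(\tilde\xi_h(z_1),\dots,\tilde\xi_h(z_m))=\Lambda(y)-n\in[0,1]^m.\]
As $S_\varphi(\alpha(n))=\delta_{\tau_n}$, the inner sum in the definition of $F$ equals $\tau_n(\Lambda(y)-n)=\varphi(\Lambda(y))$. This value does not depend on $h$, so it is also the weighted average $F(z)$.
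\end{proof}

\section{The universal foliation}\label{sec:foliation}

We first realize all manifolds inside a compact part of a foliated manifold which need not be closed.

\begin{prop}\label{prop:open}
There are a manifold $U$ with a foliation $\cF_U$ of dimension $p$ and codimension $5m+3$, and a compact set $K\subset U$, such that every connected $p$-manifold is diffeomorphic to a leaf contained in $K$. This leaf is proper, has no holonomy, and has polynomial growth of degree at most $m$.
\end{prop}

\begin{proof}
Let $C\subset\widehat Y$ be the closure of the union of all the orbits $\gamma_\varphi(\R^m)$. It is compact and lies in $\widehat Y_0$, because $w\geq1$ on it. Consider the continuous map
\[J=\bigl(F,(V_1F,\dots,V_mF)\bigr):\widehat Y_0\to E\times\Hom(\R^m,E).\]
By Proposition \ref{prop:orbit} we have $J\circ\gamma_\varphi=j(\varphi\circ\Lambda)$. Lemma \ref{lem:blowup} then gives $J(C)\subset\cK_1$. So the open set $\widehat Y_1=J^{-1}(\cT)$ contains $C$.

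On $\widehat Y_1$, the restriction of $F$ to every orbit is transverse to $G$. Therefore
\[U=\widehat Y_1\cap F^{-1}(G)\]
is a submanifold of codimension $k$ which is transverse to $\cG$. Let $\cF_U$ be the induced foliation. It has dimension $m-k=p$ and the same codimension as $\cG$. The set $K=C\cap U$ is compact, because $F(C)\subset E_0$ and $G$ is closed in $E_0$.

Given a connected $p$-manifold $W$, choose $\varphi$ by Proposition \ref{prop:tiles}. The orbit $\gamma_\varphi(\R^m)$ lies in $C$ and meets $U$ exactly in
\[L=\gamma_\varphi\bigl(Z(\varphi\circ\Lambda)\bigr).\]
By Lemma \ref{lem:blowup}, $L$ is diffeomorphic to $W$. In particular it is connected, so it is a leaf of $\cF_U$. It lies in $K$, and it is proper since $\gamma_\varphi$ is an embedding. The holonomy of a loop in $L$ is its holonomy for $\cG$. This is trivial, because the orbit is diffeomorphic to $\R^m$.

Finally, the metric on $L$ is uniformly equivalent to the one induced from $\R^m$, since $K$ is compact. Up to translation, $\varphi\circ\Lambda$ has only finitely many restrictions to unit lattice cubes. So the volume of $Z(\varphi\circ\Lambda)$ in such a cube is bounded, and intrinsic balls of radius $r\geq1$ have volume $O(r^m)$.
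\end{proof}

It remains to close up $U$ without touching $K$.

\begin{lem}\label{lem:close}
Let $(U,\cF_U)$ be a foliated manifold and $K\subset U$ a non-empty compact set. Foliate $U\times\R^2$ by the products of leaves with points. Then a neighbourhood of $K\times\{0\}$ embeds as an open foliated subset into a closed connected foliated manifold $(M,\cF)$. Every leaf of $\cF_U$ contained in $K$ is mapped onto a leaf of $\cF$.
\end{lem}

\begin{proof}
We may assume that $U$ has finitely many components $U_1,\dots,U_r$. Choose foliation charts $B_l\subset U_l$ and identify them with one another. Take the open subsets
\[U_l\times(-1,1)\ \cup\ B_l\times(-2,2)\ \subset\ U_l\times\R,\]
and glue $B_l\times(1,2)$ to $B_{l+1}\times(-2,-1)$ by $(x,t)\mapsto(x,t-3)$ for $l<r$. The gluing maps have closed graphs and preserve the product foliations. The result is a connected, non-compact foliated manifold $U'$ which contains $U\times(-1,1)$.

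Choose a function $\varrho:U'\to\R$ which equals $1$ near $K\times\{0\}$, has $0$ as a regular value, and for which $\{\varrho\geq0\}$ is compact and connected. Then
\[D=\{(x,u)\in U'\times\R:\ u^2=\varrho(x)\}\]
is a closed connected hypersurface, the double of $\{\varrho\geq0\}$. Let $\mathrm{pr}:D\to U'$ be the projection. Near $K'=K\times\{0\}\times\{1\}\subset D$ it is a diffeomorphism onto an open set. For a product metric, half the gradient of $u^2-\varrho$ is a normal field $\mathbf n$ along $D$, and $\mathbf n=\partial_u$ near $K'$.

Put $M=D\times S^1$ and $f=\mathrm{pr}\times\mathrm{id}:M\to U'\times S^1$. The map
\[TD\oplus\R\to T(U'\times\R)|_D=\mathrm{pr}^*TU'\oplus\R,\qquad(\xi,a)\mapsto\xi+a\mathbf n,\]
defines a bundle isomorphism $TM\to f^*T(U'\times S^1)$ which equals $df$ near $K'\times S^1$. Give $U'\times S^1$ the foliation by products of leaves with points, whose codimension is at least two. Composing with the projection onto its normal bundle, we obtain the data of Theorem \ref{thm:thurston}. Hence there is a foliation $\cF$ of $M$ which agrees with the product foliation near $K'\times S^1$.

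Let $L\subset K$ be a leaf of $\cF_U$, viewed in $M$, and let $L'$ be the leaf of $\cF$ containing it. Clearly $L$ is open in $L'$. A point in the closure of $L$ in $L'$ lies in the compact image of $K$, near which the two foliations agree. A small plaque through this point meets $L$ and so lies in $L$. Thus $L$ is also closed in $L'$, and $L=L'$.
\end{proof}

\begin{thm}\label{thm:main}
For every $p\geq1$ there is a closed connected manifold $M$ of dimension $11p+10$ with a $p$-dimensional $C^\infty$ foliation $\cF$ such that every connected $p$-manifold is diffeomorphic to a leaf of $\cF$. This leaf can be chosen proper, without holonomy and of polynomial growth of degree at most $2p+1$.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:close} to Proposition \ref{prop:open}. The codimension of $\cF$ is $5m+5=10p+10$. Properness, holonomy and growth of a leaf contained in $K$ are determined in a neighbourhood of $K$. They are not changed by taking the product with $\R^2$.
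\end{proof}

\section{Examples and questions}

\begin{example}
The manifolds of \cite{Ghys} and \cite{INTT} are leaves of smooth foliations of closed manifolds. The obstructions found there therefore do not extend to arbitrary codimension. For $p=3$ these examples share one foliation of a closed $43$-manifold with the Whitehead manifold and all other connected $3$-manifolds.
\end{example}

\begin{example}
For $p=4$ the foliation contains every exotic $\R^4$, including those of \cite{MS}. Every countable group is the fundamental group of a connected $4$-manifold, and hence of a leaf.
\end{example}

\begin{example}
Every closed connected $p$-manifold $W$ occurs as a compact leaf without holonomy. By Reeb stability it has a saturated neighbourhood $W\times\R^{10p+10}$. So a single foliation has open sets of compact leaves of every possible diffeomorphism type.
\end{example}

There is no conflict with \cite{AH}, since the two stretchings replace any given metric on $W$ by a very special one. They also account for the size of the codimension, as every clock and every reading head takes up a factor of $\widehat Y$.

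\begin{question}
Let $q(p)$ be the least $q$ such that every connected $p$-manifold is a leaf of some smooth codimension $q$ foliation of a closed manifold. For $p\geq3$, Theorem \ref{thm:main} and \cite{Ghys} give $2\leq q(p)\leq10p+10$. Is $q(p)$ bounded?
\end{question}

\begin{question}
Our construction uses cut-off functions and Thurston's theorem. Is every connected manifold a leaf of a real analytic foliation of a closed manifold?
\end{question}

\end{document}
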